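\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[a4paper,margin=3cm]{geometry}

\def\Prob{\mathrm{P}}
\def\Null{\mathrm{P}^{0}}
\def\E{\mathrm{E}}
\def\R{\mathbb{R}}
\def\Dir{\mathrm{Dirichlet}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Optimality of the spectral threshold for the sparse mixed membership stochastic blockmodel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When degrees are bounded, spectral methods for the mixed membership stochastic blockmodel stop working at the Kesten--Stigum threshold. We ask whether any other method can do better. For disjoint communities this is known to be possible once there are more than a few communities. We show that overlap changes the answer. Suppose that every Dirichlet parameter is at least $5$. Then, for any number of communities, any average degree and any connectivity matrix giving equal expected degrees, no estimator is correlated with the memberships at or below the threshold. Strictly below it, the model is contiguous to the Erd\H{o}s--R\'enyi graph. For a large number of communities, the critical value of the smallest Dirichlet parameter is exactly $2$: above this value the threshold can never be beaten, and below it there are models in which it can. The proof compares the information reaching a node with a Gaussian experiment, and controls that experiment by integration by parts on the simplex.
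\end{abstract}

\section{Introduction}
How much can be learned about the latent structure of a network from a single sparse graph is a central question of statistical network analysis. So is the question of whether spectral methods, which are the ones most used in practice, work whenever anything does.

For the stochastic blockmodel these questions have been studied closely, following the predictions of \citet{decelle}. Spectral methods succeed above the \emph{Kesten--Stigum threshold}. With two symmetric communities, nothing succeeds below it \citep{mns15,massoulie,mns18}. \citet{mss23} extended this to three and four symmetric communities at large degree, and recent preprints treat all degrees for three communities and, in the assortative case, for four \citep{openai3,openai4}. The pattern ends there. With four or more communities, there are parameters below the threshold at which exhaustive search finds the communities \citep{banks,abbesandon}.

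In the mixed membership stochastic blockmodel of \citet{airoldi}, each node has a Dirichlet distributed vector of community weights. \citet{rpt} observed that this model is a random dot product graph, and used the observation to prove that a spectral estimate is consistent. Much is now known when degrees diverge \citep{anandkumar,mao,jin}. At bounded degree, \citet{hs} gave an algorithm for the symmetric model that works above the Kesten--Stigum threshold, and conjectured that this is the limit of efficient estimation. Spectral results above the threshold for general low-rank models are due to \citet{sm} and \citet{als}. We know of no matching impossibility result for three or more overlapping communities. For a related Gaussian topic model there is numerical evidence with two and three topics \citep{ghorbani}.

We prove that, when the communities overlap enough, \emph{the Kesten--Stigum threshold is the exact limit of estimation, for every number of communities}. It suffices that all Dirichlet parameters are at least $5$. Neither symmetry nor large degree is required, and the critical point is included. In this range the conjecture of \citet{hs} therefore holds, even against algorithms with unlimited running time. We also find how much overlap is needed. When the number of communities is large, the threshold is exact for all connectivity matrices if the smallest Dirichlet parameter exceeds $2$, and fails to be exact for some if it is below $2$.

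The proof rests on the dot product structure. Because edge probabilities are linear in the latent position of a node, what the graph says about that node is locally a Poisson process with affine intensity. In a mean square sense, such a process is no more informative than a Gaussian observation whose precision bounds its Fisher information. This reduces a recursion on probability distributions in $k-1$ dimensions to a recursion on one number, with constants free of $k$.

\section{Sparse mixed membership stochastic blockmodels as branching processes}
Throughout, $k\ge2$, $\alpha\in(0,\infty)^k$, and $e_1,\ldots,e_k$ is the standard basis of $\R^k$. We write
\[
a=\sum_j\alpha_j,\qquad \alpha_*=\min_j\alpha_j,\qquad p=\alpha/a,\qquad b=\sqrt{a+1}.
\]

\begin{definition}[Sparse mixed membership stochastic blockmodel]
Let $B\in[0,\infty)^{k\times k}$ be symmetric. Draw $\pi_1,\ldots,\pi_n$ independently from $\Dir(\alpha)$. Given these, join each pair $i<l$ independently with probability $\pi_i^TB\pi_l/n$. The adjacency matrix is denoted by $A$ and its law by $\Prob_n$. The model is \emph{balanced}, with degree $d>0$, if $Bp=d\mathbf 1$.
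\end{definition}

If the model is not balanced, the degree of a node already carries information about its membership. As is usual, we therefore consider only balanced models. The constant matrix $B=d\mathbf 1\mathbf 1^T$ gives the Erd\H{o}s--R\'enyi law, denoted by $\Null_n$.

Equip $\R^k$ with the inner product $\ip uv=\sum_jp_ju_jv_j$, and let $H=\{u:\ip u{\mathbf 1}=0\}$. Gradients and tensor products refer to this inner product on $H$. For tensors and linear maps, $\nm\cdot$ is the Frobenius norm and $\op\cdot$ the operator norm. To a membership vector $\pi$ we attach
\[
R=(\pi_j/p_j)_{j\le k}\qquad\text{and the \emph{position}}\qquad x=x(\pi)=b(R-\mathbf 1)\in H.
\]
Let $\nu$ be the law of $x$ when $\pi\sim\Dir(\alpha)$. It has mean zero and identity covariance, and its support $\mathcal X$ is a simplex. Put $X_i=x(\pi_i)$, $\Xi=\mathcal X/(a+1)$ and $h_\xi(x)=1+\ip\xi x$. The first claim below is the dot product representation of \citet{rpt}, centred and without the assumption that $B$ is non-negative definite.

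\begin{lemma}[Dot product form]\label{lem:dot}
The matrix $K=B\,\mathrm{diag}(p)/d$ is self-adjoint and preserves $H$. Let $\Lambda=K|_H/(a+1)$ and $\lambda=\op\Lambda$. Then
\[
\pi_i^TB\pi_l=d\,(1+\ip{X_i}{\Lambda X_l}),\qquad \lambda\le 1/(a+1),\qquad \Lambda\mathcal X\subset\Xi .
\]
If $\xi=x(\omega)/(a+1)\in\Xi$, then $h_\xi(x)=\sum_j\omega_jR_j$ and $\nm\xi^2\le1/\alpha_*$.
\end{lemma}

\begin{proof}
The matrix $K$ is stochastic and reversible with respect to $p$. It is therefore a self-adjoint contraction that fixes $\mathbf 1$. It preserves the set $\{R\ge0:\ip R{\mathbf 1}=1\}$, so $K\mathcal X\subset\mathcal X$. The first formula follows from $\pi^TB\pi'=d\ip R{KR'}$, and the formula for $h_\xi$ follows in the same way. Finally, $\nm{x(e_j)}^2=(a+1)(1/p_j-1)\le(a+1)^2/\alpha_j$.
\end{proof}

The Kesten--Stigum threshold is $d\lambda^2=1$. In the symmetric model of \citet{hs}, $B=d\{(1-\epsilon/k)\mathbf 1\mathbf 1^T+\epsilon I\}$, and the threshold is $\epsilon^2d=k^2(a+1)^2$. The neighbourhood of a node is described by the following process.

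\begin{definition}[Mixed membership tree]
The root has position $x\sim\nu$. The positions of the children of a node at $x$ form a Poisson process with intensity $d(1+\ip x{\Lambda y})\nu(\mathrm dy)$. The data $D_t$ consist of the tree up to depth $t$ and the positions of the nodes at depth $t$. The posterior mean of the root is $M_t=\E(x\mid D_t)$, and for $\xi\in\Xi$ we set
\[
Q_t(\xi)=\E\left\{\frac{M_t\otimes M_t}{h_\xi(M_t)}\right\}.
\]
\end{definition}

In particular, $M_0=x$, and $Q_t(0)$ is the part of the covariance of the root that is explained by $D_t$.

\section{The threshold for estimation}
We consider the two weakest inferential goals, and allow $B$ and $\alpha$ to be known. Assume $\lambda>0$, let $Y=\pi_1^TB\pi_2-d$, and define
\[
\rho_n=\E\{\E(Y\mid A)^2\}/\E(Y^2).
\]
This is the largest squared correlation that any estimator can have with an edge probability. It does not depend on how the communities are labelled.

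\begin{definition}[Weak recovery and detection]
\emph{Weak recovery} is possible if $\liminf\rho_n>0$. \emph{Detection} is possible if there are tests of $\Null_n$ against $\Prob_n$ for which both error probabilities tend to zero.
\end{definition}

For $\alpha_*\ge2$, let $\delta=1-2/\alpha_*+1/a$, which lies in $(0,1]$.

\begin{theorem}[The Kesten--Stigum threshold is exact]\label{thm:main}
There is an absolute constant $C_*$ with the following property. Consider a balanced model, with any $k$ and $B$, such that
\[
\text{(i)}\ \ \alpha_*\ge5,\qquad\text{or}\qquad\text{(ii)}\ \ \alpha_*\ge2\ \text{ and }\ \max(a,\sqrt d)\ge C_*\delta^{-2}.
\]
\begin{enumerate}
\item[(a)] If $d\lambda^2\le1$, then $\rho_n\to0$. Moreover, $n^{-1}\sum_if_i(A)(\pi_i-p)\to0$ in probability for all scores satisfying $\sum_if_i(A)^2\le n$.
\item[(b)] If $d\lambda^2<1$, then $\Prob_n$ is contiguous to $\Null_n$, that is, $\Null_n(E_n)\to0$ implies $\Prob_n(E_n)\to0$. Hence detection is impossible, and no estimator of $B$ is consistent under both laws.
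\item[(c)] If $d\lambda^2>1$, then weak recovery and detection are possible in polynomial time.
\end{enumerate}
The conclusion $\rho_n\to0$ in (a) also holds when $k$, $\alpha$ and $B$ vary with $n$, provided that $\max(a,d)\le n^{o(1)}$ and $\delta$ stays bounded away from zero.
\end{theorem}

Parts (a) and (b) are the new results. Part (c) needs neither (i) nor (ii), and follows from known methods \citep{hs,sm}. The appendix derives (a) and (b) from the following bound, which is uniform in all the parameters.

\begin{theorem}[Non-reconstruction on the tree]\label{thm:tree}
Under (i) or (ii), if $d\lambda^2\le1$ then $\op{Q_t(0)}\le55/(\delta t)$ for all $t\ge1$.
\end{theorem}

We give the central step here and leave the Dirichlet moment calculations to the appendix. Mark each child of the root by the depth-$t$ data $D$ of its own subtree. Given the position $x$ of the root, these marks form a Poisson process with intensity
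\[
d\,\{1+\ip x{m(D)}\}\,\Prob(D_t\in\mathrm dD),\qquad m(D)=\Lambda M_t(D),
\]
and this process is $D_{t+1}$. Its Fisher information about $x$ is
\begin{equation}\label{eq:fisher}
J_t(x)=d\,\Lambda\,Q_t(\Lambda x)\,\Lambda,\qquad\text{so that}\qquad \op{J_t(x)}\le d\lambda^2\op{Q_t(\Lambda x)}.
\end{equation}
This is why we follow $Q_t(\xi)$ for all $\xi\in\Xi$ and not only for $\xi=0$. The next lemma closes the recursion, by turning any integration by parts formula for $\nu$ into a bound on $Q_{t+1}$.

\begin{lemma}[Gaussian comparison]\label{lem:key}
Let $u\in H$. Let $G_0,\ldots,G_3$ be bounded tensor fields on $\mathcal X$, with $G_r$ of order $r$, such that
\begin{equation}\label{eq:rep}
\E\{\ip uxF(x)\}=\sum_{r=0}^3\E\ip{G_r(x)}{\nabla^rF(x)}
\end{equation}
for all smooth $F:H\to\R$, where $x\sim\nu$. Then, for all $\xi\in\Xi$,
\[
\ip u{Q_{t+1}(\xi)u}\le\sum_{r=0}^3r!\,\E\left\{\frac{\op{J_t(x)}^r\,\nm{G_r(x)}^2}{h_\xi(x)}\right\}.
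\]
\end{lemma}

\begin{proof}
Since $\E M_t=0$, the total intensity is $d$ for every $x$. The likelihood of $D_{t+1}$ is therefore proportional to $\prod(1+\ip xm)$, the product being over its points. For a bounded function $f$ of $D_{t+1}$, it follows that $F(x)=\E(f\mid x)$ extends to a smooth function on $H$.

Fix $x$ in the interior of $\mathcal X$. By Lemma~\ref{lem:dot}, $1+\ip xm\ge\min_jR_j>0$. We have $F(x+y)=\E(fL_y\mid x)$, where
\[
L_y=\prod\left(1+\frac{\ip ym}{1+\ip xm}\right)=\sum_{r\ge0}\frac{\ip{y^{\otimes r}}{W_r}}{r!}
\]
and the second equality defines symmetric random tensors $W_r$. Thus $\nabla^rF(x)=\E(fW_r\mid x)$. The generating functional of the Poisson process gives
\[
\E(L_yL_{y'}\mid x)=\exp\ip y{J_t(x)y'},
\]
exactly as for a Gaussian shift with precision $J_t(x)$. Comparing coefficients, the $W_r$ are orthogonal given $x$, and $\E(\ip G{W_r}^2\mid x)\le r!\op{J_t(x)}^r\nm G^2$ for every tensor $G$ of order $r$.

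Let $S$ be the claimed upper bound. By \eqref{eq:rep} and the Cauchy--Schwarz inequality,
\[
\{\E(\ip u{M_{t+1}}f)\}^2=\Big\{\E\Big(f\sum_r\ip{G_r}{W_r}\Big)\Big\}^2\le S\,\E\{h_\xi(x)f^2\}=S\,\E\{h_\xi(M_{t+1})f^2\}.
\]
Take $f=\ip u{M_{t+1}}/h_\xi(M_{t+1})$ where this is at most $N$ in modulus and $f=0$ elsewhere, and let $N\to\infty$.
\end{proof}

The orthogonal expansion in this proof is the one underlying the bounds of \citet{bhatt}. Formulas like \eqref{eq:rep} have been used, under the name of Stein kernels, to bound Fisher information in Gaussian channels \citep{nps,fathi}. Here they must be accurate enough to give a strict contraction at the critical point.

The number $2$ arises as follows. If $\op{J_t}\le s$, then the formula constructed in the appendix gives $\op{Q_{t+1}(0)}\le s-s^2+(2/\alpha_*)s^2+O(s^3)$. The term $-s^2$ is what a Gaussian prior would give. The term $(2/\alpha_*)s^2$ is the price of the skewness of the smallest community.

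\section{Necessity of overlap}
Skewness is a real obstruction. The following criterion is a multivariate form, for sparse graphs, of the third moment condition for a discontinuous transition found by \citet{lkz}. Its proof, in the appendix, uses the Gaussian formula of \citet{lm}.

\begin{theorem}[Estimation below the threshold]\label{thm:below}
Fix any $\alpha$. Let $P$ be an orthogonal projection of $H$ with rank $m$, and let $\tau=\E\ip{X_1}{PX_2}^3$. If $\tau>2m$, there is $\sigma<1$ such that, for all sufficiently large $d$, weak recovery and detection are possible in the balanced model with $\Lambda=(\sigma/d)^{1/2}P$. In this model $d\lambda^2=\sigma$.
\end{theorem}

For $u\in H$, the Dirichlet third moment is $\E\ip ux^3=\{2b/(a+2)\}\sum_jp_ju_j^3$. If $P$ projects onto the centred indicator of community $j$, this gives
\[
\tau=\frac{4(a+1)(a-2\alpha_j)^2}{(a+2)^2\alpha_j(a-\alpha_j)},
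\]
which tends to $4/\alpha_j$ as $a\to\infty$. Since $a\ge k\alpha_*$ and $\delta\ge1-2/\alpha_*$, Theorems~\ref{thm:main} and~\ref{thm:below} combine into a dichotomy.

\begin{corollary}[The critical overlap]
For each positive $c\ne2$ there is $k_0$ such that the following holds whenever $k\ge k_0$ and $\alpha_*=c$. If $c>2$, then in every balanced model weak recovery is possible if and only if $d\lambda^2>1$. If $c<2$, there are balanced models with $d\lambda^2<1$ in which weak recovery and detection are possible.
\end{corollary}

The examples need not be asymmetric. If all $\alpha_j$ are equal and $P$ is the identity, then $\tau/m=4(k-2)(a+1)/(a+2)^2$. The threshold can then be beaten at large degree whenever
\[
2(k-2)(a+1)>(a+2)^2 .
\]
For any common value $\alpha_j<2$ this holds for all large $k$. For memberships that are uniform on the simplex it holds for $k\ge8$.

\section{Conclusion}
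With enough overlap, the mixed membership stochastic blockmodel can be weakly recovered exactly when it is above the spectral threshold, however many communities it has. For many communities, the boundary of this behaviour is at Dirichlet parameter $2$.

Some cases remain open. We do not cover $2\le\alpha_*<5$ when both $a$ and $\sqrt d$ are below $C_*\delta^{-2}$, and we have not made $C_*$ explicit. For a small number of communities the threshold may be exact for some $\alpha_*<2$; the case $\alpha=(1,1,1)$, for example, is not decided here. We make no claim about the computational cost of the procedures in Theorem~\ref{thm:below}.

\appendix
\section{Appendix}

\subsection{Integration by parts on the simplex}
Let $u\in H$ be a unit vector and write $x_u=\ip ux=b\sum_j\pi_ju_j$. Let $\E_j\phi=\E(R_j\phi)$, which is expectation under $\Dir(\alpha+e_j)$. Put
\[
\varepsilon_j=e_j/p_j-R\in H,\qquad\text{so that}\qquad\sum_j\pi_j\varepsilon_j=0 .
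\]
Moving $\pi$ in the direction $e_i-e_l$ moves $x$ in the direction $b(\varepsilon_i-\varepsilon_l)$. Let $\E_\beta$ denote expectation under $\Dir(\beta)$, with $\beta_0=\sum_j\beta_j$, and let $\phi$ be smooth. The product of $\pi_i\pi_l\phi$ and the density vanishes on the faces $\pi_i=0$ and $\pi_l=0$. Its derivative in the direction $e_i-e_l$ therefore integrates to zero. This gives the first identity below, and summing over $l$ gives the second:
\begin{align}
\E_\beta\{(\beta_l\pi_i-\beta_i\pi_l)\phi\}&=b\,\E_\beta\{\pi_i\pi_l\ip{\varepsilon_i-\varepsilon_l}{\nabla\phi}\},\label{eq:pair}\\
\E_\beta\{(\beta_0\pi_i-\beta_i)\phi\}&=b\,\E_\beta\{\pi_i\ip{\varepsilon_i}{\nabla\phi}\}.\label{eq:stein}
\end{align}

Next, let $v\in\R^k$ have mean $\bar v$ and variance $\sigma_v^2$ under the weights $\beta/\beta_0$. The $l$th coordinate of $\sum_i\pi_iv_i\varepsilon_i$ is $R_l(v_l-\pi^Tv)$, and the Dirichlet moment formula gives
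\[
\E_\beta\{\pi_l^2(v_l-\pi^Tv)^2\}=\frac{\beta_l(\beta_l+1)\{(\beta_0+1)(v_l-\bar v)^2+\sigma_v^2\}}{(\beta_0+1)(\beta_0+2)(\beta_0+3)}.
\]
Dividing by $p_l$ and summing,
\begin{equation}\label{eq:quad}
\E_\beta\Big\lVert\sum_i\pi_iv_i\varepsilon_i\Big\rVert^2\le\frac{a\beta_0\sigma_v^2}{(\beta_0+1)(\beta_0+3)}\,\max_l\frac{\beta_l+1}{\alpha_l}.
\end{equation}
We will also use that, for positive $c_1,c_2$, the minimum of $c_1\theta^2+c_2(1-\theta)^2$ is $(1/c_1+1/c_2)^{-1}$, attained at $\theta=c_2/(c_1+c_2)$.

\subsection{Proof of Theorem~\ref{thm:tree} under condition (i)}
Here $a\ge10$ and $k\le a/5$. Let $s_t=\sup_{\xi\in\Xi}\op{Q_t(\xi)}$, so that $\op{J_t(x)}\le s_t$ by \eqref{eq:fisher}. Since $\ip u{Q_t(\xi)u}$ is convex in $\xi$, it suffices to consider the vertices of $\Xi$, at which $h_\xi=R_j$. Fix $j$. Second moments under $\Dir(\alpha-e_j)$ give
\begin{equation}\label{eq:c0}
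\E(x_u^2/R_j)=\frac{(a+1)\alpha_j}{a(\alpha_j-1)}\le\Gamma_0:=\frac{5(a+1)}{4a}.
\end{equation}
In particular $s_0$ is finite.

For $i\ne j$ let $\zeta_i=\varepsilon_i-\varepsilon_j=e_i/p_i-e_j/p_j$, and note that $\sum_{i\ne j}p_iu_i\zeta_i=u$. Apply \eqref{eq:pair} with $\beta=\alpha$, and then \eqref{eq:stein} with $\beta=\alpha+e_j$:
\begin{align*}
\E(x_uF)&=b\sum_{i\ne j}p_iu_i(\E_iF-\E_jF)=\frac{a+1}a\sum_{i\ne j}u_i\E_j\{\pi_i\ip{\zeta_i}{\nabla F}\}\\
&=\E_j\ip u{\nabla F}+\frac ba\,\E_j\ip Z{\nabla^2F},\qquad Z=\sum_{i\ne j}w_i\,\varepsilon_i\otimes\zeta_i,\quad w_i=\pi_iu_i .
\end{align*}
Let $Z^s=(Z+Z^T)/2$. For any $\theta$, \eqref{eq:rep} holds with $G_0=\theta x_u$, $G_1=(1-\theta)R_ju$, $G_2=(1-\theta)(b/a)R_jZ^s$ and $G_3=0$. Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:five}
\ip u{Q_{t+1}(\xi)u}\le\theta^2\Gamma_0+(1-\theta)^2\left(s_t+s_t^2\,\frac{a+1}{a^2}\,2\E_j\nm{Z^s}^2\right).
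\end{equation}

We have $2\nm{Z^s}^2=\nm Z^2+\ip Z{Z^T}$ and $\ip{\zeta_i}{\zeta_l}=1_{i=l}/p_i+1/p_j$. Also $\ip{\varepsilon_i}{\zeta_l}=(\varepsilon_i)_l+R_j$, so the inequality of arithmetic and geometric means gives
\[
\ip Z{Z^T}=\sum_{i,l\ne j}w_iw_l\ip{\varepsilon_i}{\zeta_l}\ip{\varepsilon_l}{\zeta_i}\le\sum_{i,l\ne j}\frac{w_i^2p_l}{p_i}\ip{\varepsilon_i}{\zeta_l}^2\le\sum_{i\ne j}\frac{w_i^2}{p_i}(\nm{\varepsilon_i}^2+R_j^2).
\]
Therefore
\begin{equation}\label{eq:Z}
2\nm{Z^s}^2\le\sum_{i\ne j}\frac{u_i^2}{p_i}\pi_i^2(2\nm{\varepsilon_i}^2+R_j^2)+\frac1{p_j}\Big\lVert\sum_{i\ne j}\pi_iu_i\varepsilon_i\Big\rVert^2 .
\end{equation}
Since $\nm{\varepsilon_i}^2=(1-\pi_i)^2/p_i+\sum_{l\ne i}\pi_l^2/p_l$, second moments under $\Dir(\alpha+e_j+2e_i)$ give
\[
\E_j\{\pi_i^2(2\nm{\varepsilon_i}^2+R_j^2)\}=\frac{a\,\alpha_i(\alpha_i+1)\,\kappa_i}{(a+1)(a+2)(a+3)(a+4)},
\]
where
\begin{align*}
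\kappa_i&=2\left\{\frac{(a+1)(a+2)}{\alpha_i}-a-2+k+\frac2{\alpha_j}\right\}+a\,\frac{(\alpha_j+1)(\alpha_j+2)}{\alpha_j^2}\\
&\le0.4(a+1)(a+2)-1.6a+1.68a\le0.41(a+1)(a+2).
\end{align*}
As $\alpha_i(\alpha_i+1)\le1.2a^2p_i^2$, the first term of \eqref{eq:Z} has expectation at most $0.492a^3/\{(a+3)(a+4)\}$ under $\E_j$. For the second term, use \eqref{eq:quad} with $\beta=\alpha+e_j$ and $v=u-u_je_j$. Then $\beta_0\sigma_v^2\le a$, the maximum is at most $1.4$, and $1/p_j\le a/5$. So the second term has expectation at most $0.28a^3/\{(a+2)(a+4)\}$.

The coefficient of $s_t^2$ inside the bracket in \eqref{eq:five} is thus at most $\Gamma_2:=0.78a/(a+1)$. Minimising over $\theta$,
\[
\frac1{s_{t+1}}\ge\frac1{\Gamma_0}+\frac1{s_t+\Gamma_2s_t^2}\ge\frac1{s_t}+\frac1{\Gamma_0}-\Gamma_2=\frac1{s_t}+\frac{0.02a}{a+1}\ge\frac1{s_t}+\frac1{55}.
\]
Hence $s_t\le55/t$.\qed

\subsection{Proof of Theorem~\ref{thm:tree} under condition (ii)}
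To reach the constant $2$ we need one more derivative. For a tensor field $G$ of order $r$, write $[G]=\E\ip G{\nabla^rF}$.

\begin{lemma}\label{lem:three}
Let $\alpha_*\ge2$. There are polynomial tensor fields $V_r=V_r(u)$, $r=1,2,3$, of order $r$, of degree at most $4$ in $x$ and linear in $u$, such that for all smooth $F$,
\[
[x_u]=[u]+[V_1]=[u]+[V_2]+[V_3].
\]
Moreover $\E V_1=0$, and for $\nm u=1$ the numbers $\gamma_r=\E\nm{V_r}^2$ satisfy
\[
\gamma_1\le1/2,\qquad2\gamma_2\le1-\delta,\qquad\gamma_2+\gamma_3\le1.
\]
\end{lemma}

\begin{proof}
Let $\Phi_r=\ip{\varepsilon_j^{\otimes r}}{\nabla^rF}$. Since $\varepsilon_j$ equals a constant minus $x/b$, we have $b\ip{\varepsilon_j}{\nabla\Phi_r}=b\Phi_{r+1}-r\Phi_r$. So \eqref{eq:stein} with $\beta=\alpha$ gives $(a+r)\E_j\Phi_r=a\E\Phi_r+b\E_j\Phi_{r+1}$. Multiplying by $p_ju_j$ and summing,
\[
(a+r)[U_r]=a[\bar U_r]+b[U_{r+1}],\qquad U_r=\sum_j\pi_ju_j\varepsilon_j^{\otimes r},\quad\bar U_r=\sum_jp_ju_j\varepsilon_j^{\otimes r}.
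\]
Here $bU_0=x_u$, $\bar U_0=0$ and $\bar U_1=u$. The cases $r=0,1,2$ give the two identities, with
\[
V_1=\frac{a+1}aU_1-u,\qquad V_2=\frac b{a+2}\bar U_2,\qquad V_3=\frac{a+1}{a(a+2)}U_3 .
\]
Taking $F$ linear shows that $\E V_1=0$. By \eqref{eq:quad}, $1+\gamma_1\le\frac32(a+1)/(a+3)$, so $\gamma_1\le1/2$.

Now note that $a\ge4$ and $k\le a/2$. Put $z_j=e_j/p_j-\mathbf 1$ and $T=\sum_jp_ju_jz_j\otimes z_j$. Then $\bar U_2=T-(u\otimes x+x\otimes u)/b$. From $\ip{z_j}{z_l}=1_{j=l}/p_j-1$ we get $\nm T^2=\sum_ju_j^2-2\le a/\alpha_*-2$. Hence
\begin{equation}\label{eq:g2}
\gamma_2=\frac{a+1}{(a+2)^2}\left(\nm T^2+\frac{2k}{a+1}\right)\le\frac{(a+1)(a/\alpha_*-1)}{(a+2)^2}.
\end{equation}
As $2a(a+1)\ge(a+2)^2$ for $a\ge4$, this gives $2\gamma_2\le2/\alpha_*-1/a=1-\delta$.

For $\gamma_3$, the inequality $2|u_ju_l|\le u_j^2+u_l^2$ gives
\begin{equation}\label{eq:schur}
\E\nm{U_3}^2\le\max_j\,\E_j\sum_l\pi_l|\ip{\varepsilon_j}{\varepsilon_l}|^3 .
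\end{equation}
For $l\ne j$, the inner product $\ip{\varepsilon_j}{\varepsilon_l}=\sum_i\pi_iR_i-R_j-R_l$ lies between $-(R_j+R_l)$ and $\sum_{i\ne j}\pi_iR_i$. By Jensen's inequality, the terms with $l\ne j$ contribute at most
\[
\sum_{l\ne j}\E_j[\pi_l\{(R_j+R_l)^3+R_l^3\}]\le\frac{49.5\,a^3}{(a+2)(a+3)(a+4)}.
\]
Here we used $\sum_l\E_j\pi_l=1$ and the bound
\[
\E_{\alpha+e_j+e_l}(R_j^rR_l^{3-r})\le\frac{\mu_r\mu_{3-r}\,a^3}{(a+2)(a+3)(a+4)},\qquad(\mu_0,\mu_1,\mu_2,\mu_3)=(1,\tfrac32,3,\tfrac{15}2).
\]

For $l=j$, put $c=a-\alpha_j\ge2$ and $\vartheta_i=\pi_i/(1-\pi_j)$ for $i\ne j$. Then
\[
\nm{\varepsilon_j}^2=a(1-\pi_j)^2\Big(\frac1{\alpha_j}+\sum_{i\ne j}\frac{\vartheta_i^2}{\alpha_i}\Big).
\]
Under $\Dir(\alpha+2e_j)$, the vector $\vartheta$ is Dirichlet with parameters $(\alpha_i)_{i\ne j}$ and is independent of $\pi_j$. Under this law,
\begin{gather*}
\E\Big(\sum_i\frac{\vartheta_i^2}{\alpha_i}\Big)^3\le\sum_i\frac{\E\vartheta_i^4}{\alpha_i^3}\le\frac{7.5}{(c+1)(c+2)(c+3)}\le\frac8{(c+2)^3},\\
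\E(1-\pi_j)^6=\frac{c(c+1)\cdots(c+5)}{(a+2)\cdots(a+7)}\le\frac{(c+2)^3(c+4)^3}{(a+3)^6}.
\end{gather*}
By Minkowski's inequality and $(c+2+2\alpha_j)(c+4)\le(a+3)^2$, the mean of $\nm{\varepsilon_j}^6$ under this law is at most $(a/\alpha_j)^3$. The term $l=j$ in \eqref{eq:schur} is therefore at most
\[
\frac{\alpha_j+1}{a+1}\,\frac{a^3}{\alpha_j^3}\le\frac{3a^3}{8(a+1)}.
\]
Finally, $(a+2)(a+3)(a+4)\ge(a+1)^2(a+7)\ge11(a+1)^2$. Together with \eqref{eq:g2}, these bounds give
\[
(a+2)^2(\gamma_2+\gamma_3)\le(a+1)\left(\frac a2-1\right)+\frac38a(a+1)+\frac92a=\frac{7a^2+35a-8}8\le(a+2)^2.\qedhere
\]
\end{proof}

In the rest of this subsection, $C,C_1,C_2$ are absolute constants. Since $\alpha_*\ge1$, the law $\nu$ is log-concave. For such a law, in any dimension, the $L^q$ norm of a polynomial is at most its $L^1$ norm times a constant depending only on $q$ and the degree \citep{cw}. Next, $R_j$ is a conditional expectation of $g/\alpha_j$, where $g\sim\mathrm{Gamma}(\alpha_j)$. Since $\alpha_j\ge2$, Jensen's inequality gives $\E R_j^{-3/2}\le C$, and so $\E h_\xi^{-3/2}\le C$ on $\Xi$ by convexity. Write $1/h_\xi=1-\ip\xi x/h_\xi$ and use H\"older's inequality with exponents $6,6,3/2$. For every non-negative polynomial $\phi$ of degree at most $8$, we obtain
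\begin{equation}\label{eq:tilt}
\E(\phi/h_\xi)\le(1+C\nm\xi)\,\E\phi,\qquad\E(\phi\nm{\Lambda x}/h_\xi)\le C\nm\Lambda\,\E\phi .
\end{equation}

Define $s_0=1$ and $s_{t+1}=s_t-\delta s_t^2/14$. We prove by induction that, for an absolute constant $L$,
\begin{equation}\label{eq:ind}
\op{Q_t(\xi)}\le s_t+Ls_t^2\nm\xi\qquad\text{for all }\xi\in\Xi .
\end{equation}
This proves the theorem, because $1/s_{t+1}\ge1/s_t+\delta/14$. For $t=0$, \eqref{eq:ind} follows from \eqref{eq:tilt} if $L\ge C$. Assume it for some $t$, and write $s=s_t$.

\emph{Choice of weights.} Let $w=2\gamma_2+6s\gamma_3$, and let $\theta_0,\theta_1\in[0,1]$ minimise
\[
\theta_0^2+(1-\theta_0)^2\{s+s\theta_1^2/2+(1-\theta_1)^2s^2w\}.
\]
Then $\theta_0\le3s/2$ and $\theta_1\le2sw\le12s$, and the minimum value $S$ satisfies
\[
\frac1S=\frac1s+1-\frac w{1+yw},\qquad y=3s.
\]
By Lemma~\ref{lem:three}, $w\le2\gamma_2(1-y)+2y$. If $y\ge1$, then $w\le2y$ and $w/(1+yw)\le2/3$. If $y\le1$, then $w\le1+y-\delta(1-y)\le2$, and
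\[
1-\frac w{1+yw}=\frac{1-(1-y)w}{1+yw}\ge\frac{y^2+\delta(1-y)^2}3\ge\frac\delta6 .
\]
In both cases $S\le s/(1+\delta s/6)\le s-\delta s^2/7$.

\emph{The representation.} Fix $\xi\in\Xi$, write $h=h_\xi$, and let $V_\xi=\{\xi+V_1(\xi)\}\otimes u$. Lemma~\ref{lem:three}, applied to the vector $\xi$ and the function $\ip u{\nabla F}$, gives $[hu]=[u]+[V_\xi]$ and $\E\nm{V_\xi}^2\le\frac32\nm\xi^2$. Hence \eqref{eq:rep} holds with
\begin{align*}
G_0&=\theta_0x_u,&G_1&=(1-\theta_0)(hu+\theta_1V_1),\\
G_2&=(1-\theta_0)\{(1-\theta_1)V_2-V_\xi\},&G_3&=(1-\theta_0)(1-\theta_1)V_3 .
\end{align*}
Because $\E h=1$ and $\E V_1=0$,
\[
\E(\nm{G_1}^2/h)=(1-\theta_0)^2\{1+\theta_1^2\,\E(\nm{V_1}^2/h)\}.
\]
So, in the sum below, the only term of order $s$ does not depend on $\xi$. All the other terms carry a factor that is $O(s^2)$. By \eqref{eq:tilt} and $\nm\xi\le1$,
\[
\sum_{r=0}^3r!\,s^r\,\E(\nm{G_r}^2/h)\le S+C_1s^2\nm\xi .
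\]

\emph{The induction step.} By \eqref{eq:fisher} and \eqref{eq:ind}, $\op{J_t(x)}\le s(1+Ls\nm{\Lambda x})$. As $s\le1$ and $\nm{\Lambda x}\le1$, this gives $\op{J_t(x)}^r\le s^r+(1+L)^3s^2\nm{\Lambda x}$ for $r\le3$. Since $\E\nm{G_r}^2\le C$, Lemma~\ref{lem:key} and \eqref{eq:tilt} yield
\[
\op{Q_{t+1}(\xi)}\le s-\delta s^2/7+C_1s^2\nm\xi+C_2(1+L)^3s^2\nm\Lambda ,
\]
where $C_1$ and $C_2$ do not depend on $L$. Fix $L=\max(C,2C_1)$. Since $s^2\le2s_{t+1}^2$, we have $C_1s^2\le Ls_{t+1}^2$. By Lemma~\ref{lem:dot}, the assumption $d\lambda^2\le1$ and condition (ii),
\[
\nm\Lambda^2\le k\lambda^2\le\lambda\le1/\max(a,\sqrt d)\le\delta^2/C_* .
\]
If $C_*$ is large enough, then $C_2(1+L)^3\nm\Lambda\le\delta/14$. This gives \eqref{eq:ind} for $t+1$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
The passage from the tree to the graph follows the approach of \citet{mns15}.

\begin{lemma}\label{lem:graph}
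Fix $t\ge1$, and suppose that $\alpha_*\ge2$ and $\max(a,d)\le n^{o(1)}$. Uniformly over linear maps $W$ of $H$,
\[
\E\{\E(\ip{X_1}{WX_2}\mid A)^2\}\le\{\op{Q_t(0)}+o(1)\}\nm W^2 .
\]
\end{lemma}

\begin{proof}
Positions have norm at most $a+1$, and the entries of $B$ are at most $da$. Let $N_-$ and $N$ be the sets of nodes at distance less than $t$ and at most $t$ from node $1$. Let $D$ consist of the edges meeting $N_-$ and the positions of the nodes in $N\setminus N_-$. By Markov's inequality, the following hold outside an event of probability $O(n^{-1/20})$:
\[
|N|\le n^{1/10},\qquad2\notin N,\qquad D\text{ is a tree},\qquad\sum_j\Big|n^{-1}\sum_i\pi_{ij}-p_j\Big|\le n^{-2/5}.
\]

Let $\mathcal G$ be generated by $A$ and $(X_i)_{i\notin N_-}$. Given $\mathcal G$, the density of $(X_i)_{i\in N_-}$ with respect to the product of copies of $\nu$ is proportional to
\[
\prod_{\text{edges meeting }N_-}\pi_i^TB\pi_l\prod_{\text{non-edges meeting }N_-}(1-\pi_i^TB\pi_l/n).
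\]
On the event above, the first product defines the posterior of the tree model given $D_t=D$. Since $Bp=d\mathbf 1$, the logarithm of the second product is $-d|N_-|+O(n^{-1/4})$, uniformly in the positions in $N_-$. Hence $\E(X_1\mid\mathcal G)=M_t(D)+O(an^{-1/4})$ on that event.

Now delete node $2$. The resulting neighbourhood of node $1$ is independent of $X_2$, and it is unchanged unless $2\in N$. Explore it breadth first. While at most $n^{1/10}$ nodes have been reached, the positions of the others are conditionally independent, with density $1+O(n^{-4/5})$ with respect to $\nu$. Each offspring process is then within total variation $O(n^{-3/4})$ of its Poisson counterpart. So the law of $(D,X_2)$ is within total variation $O(n^{-1/20})$ of that of an independent pair $(D_t,X_2)$.

For an independent pair, $\E\ip{M_t}{WX_2}^2\le\op{Q_t(0)}\nm W^2$. All the inner products involved are at most $(a+1)^2\nm W=n^{o(1)}\nm W$ in modulus. The claim therefore holds with $\mathcal G$ in place of $A$, and Jensen's inequality completes the proof.
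\end{proof}

That the failure of weak recovery implies contiguity is known for finite sets of labels \citep{coja,mss24}. We adapt the truncated second moment argument to continuous positions.

\begin{lemma}\label{lem:contig}
Fix a balanced model with $d\lambda^2<1$, and let $P$ be an orthogonal projection with $P\Lambda=\Lambda$. If $\E\{\E(\ip{X_1}{PX_2}\mid A)^2\}\to0$ along a subsequence, then $\Prob_n$ is contiguous to $\Null_n$ along it.
\end{lemma}

\begin{proof}
Let $\mathcal L_X$ be the likelihood ratio of the graph with respect to $\Null_n$, given positions $X$, and let $\mathcal L=\E_X\mathcal L_X$. Write $\E^0$ for expectation under $\Null_n$. For two sets of positions let $O=n^{-1}\sum_iPX_i\otimes PX_i'$. If $X$ and $X'$ are independent draws from the posterior, the hypothesis gives $\E\nm O^2\to0$. Fix $\eta>0$, and let $\mathcal E$ be the event that $\nm O\le\eta$ has posterior probability at least $1/2$. Then $\Prob_n(\mathcal E)\to1$, and on $\mathcal E$,
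\[
\mathcal L^2\le2\,\E_{X,X'}(\mathcal L_X\mathcal L_{X'}1_{\nm O\le\eta}),
\]
where $X$ and $X'$ are now independent draws from the prior. With $C$ depending on the model,
\[
\E^0(\mathcal L_X\mathcal L_{X'})=\prod_{i<l}\left(1+\frac d{n-d}\ip{X_i}{\Lambda X_l}\ip{X_i'}{\Lambda X_l'}\right)\le C\exp(nd\lambda^2\nm O^2/2).
\]
Under the prior, $O$ is an average of independent, bounded, centred vectors with covariance at most the identity. Choose $\sigma\in(d\lambda^2,1)$. If $\eta$ is small, Bernstein's inequality on a finite net of the unit sphere gives $\Prob(\nm O\ge z)\le Ce^{-\sigma nz^2/2}$ for $0\le z\le\eta$. Therefore $\E^0(\mathcal L^21_{\mathcal E})$ is bounded. By the Cauchy--Schwarz inequality, $\Prob_n(E_n\cap\mathcal E)\le C\,\Null_n(E_n)^{1/2}$.
\end{proof}

\begin{proof}[Proof of parts (a) and (b)]
Apply Lemma~\ref{lem:graph} with $W=\Lambda$. Since $\E Y^2=d^2\nm\Lambda^2$, Theorem~\ref{thm:tree} gives $\rho_n\le55/(\delta t)+o(1)$ for every $t$. Hence $\rho_n\to0$, also when the parameters vary as stated.

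For fixed parameters, let $\Omega_{il}=\E(\ip{X_i}{X_l}\mid A)$. Taking $W$ to be the identity gives $\E\Omega_{12}^2\to0$. By the Cauchy--Schwarz inequality,
\[
\E\Big\lVert n^{-1}\sum_if_iX_i\Big\rVert^2=n^{-2}\,\E\sum_{i,l}f_if_l\Omega_{il}\le\Big(n^{-2}\sum_{i,l}\E\Omega_{il}^2\Big)^{1/2}\to0 .
\]
This proves (a). Part (b) is Lemma~\ref{lem:contig} with $P$ the identity.
\end{proof}

\begin{proof}[Proof of part (c)]
The matrix $(\pi_i^TB\pi_l/n)_{i,l}$ has rank at most $k$ and entries $O(1/n)$. With high probability its row sums are $d+o(1)$, and the unit vectors in its range have entries $O(n^{-1/2})$. Its eigenvalues, apart from $n-k$ zeros, converge to $d$ and the eigenvalues of $d\Lambda$. For such matrices, \citet[Theorem~2]{sm} show that the eigenvalues exceeding $\sqrt d$ in modulus are matched, up to $o(1)$, by eigenvalues of the non-backtracking matrix, and that its other eigenvalues have modulus at most $\sqrt d+o(1)$. Its second largest modulus therefore tends to $d\lambda>\sqrt d$ under $\Prob_n$, and is at most $\sqrt d+o(1)$ under $\Null_n$. This gives detection.

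For recovery we use self-avoiding walks, as in \citet{hs}. Let $\ell=O(\log n)$ be odd with $(d\lambda^2)^\ell\ge n$, and let
\[
\hat Y=\sum_\gamma\prod_{\{i,l\}\in\gamma}(A_{il}-d/n),
\]
where $\gamma$ ranges over the self-avoiding paths of length $\ell$ from $1$ to $2$ in the complete graph. Then
\[
\E(\hat YY)=\{1+o(1)\}\,d^{\ell+1}\mathrm{tr}(\Lambda^{\ell+1})/n\ge\{1+o(1)\}(d\lambda)^{\ell+1}/n .
\]
For the second moment, suppose that $\gamma'$ shares $e$ edges with $\gamma$ and makes $c$ excursions from it. An excursion is a subpath with both ends on $\gamma$ but no edge or interior node on $\gamma$. The union has $2\ell-e$ edges and $2\ell-e-c-1$ nodes other than $1$ and $2$. It splits into at most $3c+1$ chains, each wholly shared or wholly unshared. After integrating out its interior positions, a chain of length $r$ contributes at most $C(d/n)^r$ in modulus if it is shared, and $C(d\lambda/n)^r$ if it is not. Summed over labellings, each shape of the pair thus contributes at most
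\[
C^{c+1}n^{-1-c}(d\lambda)^{2\ell}(d\lambda^2)^{-e}.
\]
For $c=0$ there is one shape, with $e=\ell$. For $c=1$ there are at most $e+1$ shapes for each $e$. In general there are at most $(\ell+1)^{3c}$ shapes. Hence $\E\hat Y^2\le C(d\lambda)^{2\ell}/n^2$, and the correlation of $\hat Y$ with $Y$ is bounded below.

To compute an estimate, colour the nodes at random with $\ell+1$ colours and sum over the paths whose colours are distinct, which takes polynomial time \citep{ayz}. Rescale, and average over $e^{O(\ell)}$ colourings. This leaves $\E(\hat YY)$ unchanged and multiplies each term of the second moment by a factor in $[0,2]$, so the same bound holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:below}}
The model is given by $B_{jl}=d\{1+\ip{x(e_j)}{\Lambda x(e_l)}\}$. It is balanced, and its entries lie in $[d/2,3d/2]$ when $d$ is large. Let $z_i=PX_i$, viewed as vectors in $\R^m$.

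First consider the Gaussian observations $(\sigma/n)^{1/2}\ip{z_i}{z_l}+N_{il}$, $i<l$, with independent standard normal $N_{il}$. Let $\Delta_n$ be the Kullback--Leibler divergence of their law from pure noise. Let $\psi(s)$ be the divergence of the law of $\sqrt s\,z_1+N$ from that of $N$, where $N$ is standard normal in $\R^m$. The finite rank formula of \citet{lm} expresses $\lim\Delta_n/n$ as a supremum over non-negative definite $m\times m$ matrices. Evaluating it at the matrix $qI$ gives
\begin{equation}\label{eq:lm}
\lim_n\Delta_n/n\ge\psi(\sigma q)-\sigma mq^2/4\qquad\text{for every }q\ge0 .
\end{equation}

Let $1+g$ be the density ratio in the definition of $\psi(s)$. Its Hermite expansion gives $g(N)=s(\nm N^2-m)/2+O(s^{3/2})$ in $L^4$. So $\E g^3=ms^3+o(s^3)$ and $\E g^4=O(s^4)$. Also
\[
\E g^2=\E\exp(s\ip{z_1}{z_2})-1=ms^2/2+\tau s^3/6+O(s^4).
\]
Since $(1+g)\log(1+g)=g+g^2/2-g^3/6+O(g^4)$ uniformly over $g\ge-1$,
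\[
\psi(s)=ms^2/4+(\tau-2m)s^3/12+o(s^3).
\]
As $\tau>2m$, the right side of \eqref{eq:lm} is positive for $\sigma=1$ and some small $q$. By continuity it is positive for some $\sigma<1$, which we now fix.

Replace the Gaussian observations by edge indicators, one pair at a time, both in the model and in the reference law. Let $\hat y$ be the posterior mean of $\ip{z_i}{z_l}$ given the observations on all other pairs. By the chain rule, a Gaussian observation on this pair adds $\sigma\E\hat y^2/(2n)+O(n^{-3/2})$ to the divergence. An edge indicator adds $\sigma\E\hat y^2/(2n)+O(d^{-1/2}/n)+O(d^2/n^2)$. Summing over pairs, the likelihood ratio $\mathcal L$ of $\Prob_n$ to $\Null_n$ satisfies
\[
\E\log\mathcal L=\Delta_n+O(nd^{-1/2})+o(n)
\]
under $\Prob_n$. For large $d$, this is eventually at least $cn$ for some $c>0$.

Changing one edge changes $\log\mathcal L$ by $O(1)$. Write $A$ as a function of the $\pi_i$ and one independent uniform variable for each pair. Resampling a uniform variable changes an edge with probability $O(d/n)$. Resampling one $\pi_i$ changes a number of edges whose second moment is $O(d^2)$. By the Efron--Stein inequality, $\log\mathcal L$ has variance $O(n)$ under $\Prob_n$. Hence
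\[
\Prob_n(\mathcal L>e^{cn/2})\to1,\qquad\text{whereas}\qquad\Null_n(\mathcal L>e^{cn/2})\le e^{-cn/2},
\]
and detection is possible.

Finally, in this model $\rho_n=m^{-1}\E\{\E(\ip{X_1}{PX_2}\mid A)^2\}$. If $\rho_n$ tended to zero along a subsequence, Lemma~\ref{lem:contig} would contradict detection. So $\liminf\rho_n>0$.\qed

\end{document}
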